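\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{observation}[thr]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\newtheorem{pr}[thr]{Problem}
\numberwithin{equation}{section}

\def\psd{\operatorname{PSD\, rank}}
\def\rk{\operatorname{rank}}
\def\tr{\operatorname{tr}}
\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\E{\mathcal{E}}
\def\SS{\mathcal{S}}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[The complexity of approximating the PSD rank]{The complexity of approximating \\ the positive semidefinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shitov proved that computing the PSD rank is $\exists\R$-complete. We show that, for every fixed $\varepsilon>0$, it is $\exists\R$-hard even to distinguish $N\times N$ matrices of PSD rank at most $N^\varepsilon$ from those of PSD rank greater than $N^{1/4}$. The reduction is randomized, with one-sided error. Unless $\exists\R\subseteq\mathrm{BPP}$, the PSD rank therefore cannot be approximated in polynomial time within a factor of $N^{1/4-\varepsilon}$, or within any fixed power of its value.
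\end{abstract}

\maketitle

\section{Introduction}

A \textit{PSD factorization} of size $k$ of a matrix $M$ consists of real positive semidefinite $k\times k$ matrices $A_i$, $B_j$ such that $M(i|j)=\tr(A_iB_j)$ for all $i,j$. The least possible size is the \textit{PSD rank} of $M$. This invariant governs the sizes of semidefinite formulations of optimization problems; see the survey~\cite{PSD}, and see~\cite{LRS,KL} for lower bounds on explicit matrices.

Shitov~\cite{Sh17} showed that deciding whether $\psd(M)\le k$ is polynomial-time equivalent to the existential theory of the reals. He later extended this to complex factorizations~\cite{Sh23} and gave a polynomial-time algorithm for every fixed $k$~\cite{Sh18}; these results are collected in~\cite[entry A22]{Comp}. The reduction in~\cite{Sh17} separates the value $k$ from $k+1$, so it leaves open the question of Fawzi, Gouveia, Parrilo, Robinson, and Thomas~\cite[Section~9]{PSD} whether the PSD rank can be approximated within a constant factor. We are not aware of a published result that excludes this. We study the following promise problem, in which $0<\varepsilon<1/4$ is fixed.

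\begin{pr}\label{prgap}
(GAP PSD RANK.) Given a nonnegative integer $N\times N$ matrix $M$, answer yes if $\psd(M)\le N^\varepsilon$, and answer no if $\psd(M)>N^{1/4}$.
\end{pr}

We prove that, up to randomization, this problem is as hard as computing the PSD rank exactly.

Our argument uses three known ideas. Scheiderer~\cite{Sch} showed that semidefinite representations give rise to local sums of squares, and he used this to refute the Helton--Nie conjecture. Gouveia, Robinson, and Thomas~\cite{GRT}, following~\cite{FRT}, bounded the PSD ranks of generic polytopes by counting transcendence degrees; this count is the source of our exponent $1/4$. Finally, a moment matrix of low rank yields a real solution by the flat extension argument of Curto and Fialkow~\cite{CF}. (Low-rank moment matrices are also used in~\cite{GRTa} to prove the hardness of a rank problem over finite fields.) The main new step is the construction of a polynomial of degree eight whose local representations as a sum of squares encode moment matrices of exponential size.

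\section{$\exists\R$ and approximation}

We write ETR for the problem of deciding whether a quantifier-free formula over $(\R,+,-,\cdot,<,0,1)$ is satisfiable. The class $\exists\R$ consists of the problems that reduce to ETR in polynomial time, and it contains NP. The condition $\psd(M)\le k$ can be written as such a formula, so Problem~\ref{prgap} reduces to ETR. Our main result is the converse.

\begin{thr}\label{thrmain}
For every fixed $\varepsilon\in(0,1/4)$, GAP PSD RANK is $\exists\R$-complete under randomized polynomial-time reductions with one-sided error.
\end{thr}

We prove a more precise statement. Logarithms are to the base two.

\begin{thr}\label{thrquant}
There are a constant $C$ and a randomized algorithm with the following properties. Given an instance $\Phi$ of ETR of length $\lambda\ge2$ and an integer $N\ge4$ with $N\ge(\lambda\log N)^C$, the algorithm runs in time $N^{O(1)}$ and returns a nonnegative integer $N\times N$ matrix $M$.

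\noindent\textup{(1)} If $\Phi$ is satisfiable, then $\psd(M)\le(\lambda\log N)^C$ for all random choices.

\noindent\textup{(2)} Otherwise, $\psd(M)>N^{1/4}$ with probability at least $1-2^{-N}$.
\end{thr}

The matrix will have the entries $F(p_j-p_i)$, where $F$ is a polynomial constructed from $\Phi$ and $p_1,\ldots,p_N$ are random points. Section~3 replaces $\Phi$ by a quadratic system and gives a criterion for its solvability. In Section~4, we show that a small factorization of such a random matrix makes $F$ a sum of few squares of analytic functions. Section~5 restates the criterion as a completion problem that depends on parameters, and Section~6 turns that problem into the polynomial $F$. The proofs of both theorems are completed in Section~7.

\section{An $\exists\R$-complete problem and its moments}

By~\cite[Theorem~3.3]{Sh17}, it is $\exists\R$-complete to decide whether a polynomial $f$ has a real zero, where $f$ is given as a sum of terms $\pm x_{i_1}\cdots x_{i_k}$ and all its real zeros have coordinates in $[-1,1]$. Introducing a new variable for every partial product in these terms, we obtain the following.

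\begin{observation}\label{obsquad}
From $\Phi$, one can construct in polynomial time a system $\Gamma$ of integer polynomials of degree at most two in $x_1,\ldots,x_n$ such that $\Gamma$ has a common real zero if and only if $\Phi$ is satisfiable, and all such zeros lie in $[-1,1]^n$.
\end{observation}

We fix $\Gamma$ and a positive integer $L$, and we put $\ell=nL$ and $m=\ell+1$. Consider the $m$ variables $X_0$ and $X_{i,j}$, where $1\le i\le n$ and $0\le j<L$. When convenient, we list them as $X_0,\ldots,X_\ell$, and we index the coordinates of $\R^m$ in the same way. The \textit{specialization} of a polynomial in these variables is obtained by the substitution
\begin{equation}\label{eqspec}
X_0\mapsto1,\qquad X_{i,j}\mapsto x_i^{2^j}.
\end{equation}
For $q\in\Gamma$, let $\tilde q$ be the quadratic form in $X_0,X_{1,0},\ldots,X_{n,0}$ that specializes to $q$.

\begin{defn}\label{defH}
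Let $\tilde\Gamma$ consist of the forms $\tilde q$ with $q\in\Gamma$ and the forms $X_{i,j}^2-X_0X_{i,j+1}$ with $j<L-1$. We denote by $\H$ the space of symmetric $m\times m$ matrices $R$ such that $\sum c_{ij}R_{ij}=0$ for every form $\sum c_{ij}X_iX_j$ in $\tilde\Gamma$.
\end{defn}

A real zero of $\Gamma$ gives, through~\eqref{eqspec}, a vector
\begin{equation}\label{eqw}
w\in[-1,1]^m\quad\mbox{with}\quad w_0=1,\quad ww^\top\in\H.
\end{equation}
The next lemma goes in the opposite direction. We write $e_0=(1,0,\ldots,0)$.

\begin{lem}\label{lemflat}
Let $g<2^L$, and let $a:\R^m\to\R^g$ be a homogeneous polynomial map of degree $\ell+1$ with $\partial_0a(e_0)\ne0$. Assume that the matrix with the entries $\langle\partial_ia(u),\partial_ja(v)\rangle$ lies in $\H$ for all $u,v\in\R^m$. Then $\Gamma$ has a real zero.
\end{lem}

\begin{proof}
\textit{Step 1.} Write $a(u)=T((u\cdot X)^{\ell+1})/(\ell+1)$, where $T$ is a linear map from the forms of degree $\ell+1$ to $\R^g$. Then $\partial_ia(u)=T(X_i(u\cdot X)^\ell)$. The powers $(u\cdot X)^\ell$ span the forms of degree $\ell$, so the matrix with the entries $\langle T(X_if),T(X_jh)\rangle$ lies in $\H$ for all such forms $f,h$.

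These matrices are symmetric. Hence, for monomials $\mu,\nu$ of degree $\ell+1$, the number $\langle T\mu,T\nu\rangle$ does not change when a variable of $\mu$ is exchanged with a variable of $\nu$. It therefore depends only on $\mu\nu$, and we get a linear functional $H$ on the forms of degree $2\ell+2$ with $H(\mu\nu)=\langle T\mu,T\nu\rangle$. By Definition~\ref{defH}, it vanishes on all multiples of the forms in $\tilde\Gamma$.

\textit{Step 2.} Replacing a factor $X_{i,j}^2$ of a monomial by $X_0X_{i,j+1}$ changes neither its specialization nor the value of $H$. Repeated replacements lead to a monomial in which every $X_{i,j}$ with $j<L-1$ occurs at most once. By the uniqueness of binary expansions, such a monomial is determined by its degree and its specialization. So $H(f)$ depends only on the specialization $\bar f$ of $f$, and we write $H(f)=E(\bar f)$.

\textit{Step 3.} Since $g<2^L$, every monomial $\omega$ in $x_1,\ldots,x_n$ of degree at most $g$ is the specialization of a monomial $\mu_\omega$ of degree $\ell$. Put $\kappa_\omega=T(X_0\mu_\omega)$. Then
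$$\langle\kappa_\omega,\kappa_{\omega'}\rangle=E(\omega\omega'),\qquad \kappa_1=\partial_0a(e_0)\ne0.$$
Let $V_j$ be the span of the $\kappa_\omega$ with $\deg\omega\le j$. The spaces $V_0\subseteq\ldots\subseteq V_g$ are nonzero subspaces of $\R^g$, so $V_j=V_{j+1}$ for some $j<g$.

\textit{Step 4.} Let $\omega,\omega'$ range over the monomials of degree at most $j$. We have $\kappa_{x_i\omega}\in V_j$ and $\langle\kappa_{x_i\omega},\kappa_{\omega'}\rangle=\langle\kappa_\omega,\kappa_{x_i\omega'}\rangle$. Thus $W_i\kappa_\omega=\kappa_{x_i\omega}$ is a well-defined symmetric operator on $V_j$. The equality $\langle W_iW_{i'}\kappa_\omega,\kappa_{\omega'}\rangle=E(x_ix_{i'}\omega\omega')$ shows that these operators commute. For $q\in\Gamma$, we get
$$\langle q(W_1,\ldots,W_n)\kappa_\omega,\kappa_{\omega'}\rangle=E(q\omega\omega')=H(\tilde q\mu_\omega\mu_{\omega'})=0.$$
So the eigenvalues of $W_1,\ldots,W_n$ on a common eigenvector form a real zero of $\Gamma$.
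\end{proof}

\section{Auxiliary results on PSD rank}

Let $\Omega=[0,1/m]^d$. The \textit{kernel} of a polynomial $\varphi$ in $d$ variables is the infinite matrix with the entries $\varphi(p-p')$, where $p,p'\in\Omega$. We write $\rk\varphi$ and $\psd\varphi$ for its rank and PSD rank. The first two parts of the next observation are standard~\cite{PSD}; they follow by taking direct sums, tensor products, and rank-one factors. The third follows by expanding into monomials.

\begin{observation}\label{obsrules}
\textup{(1)} The rank is subadditive and submultiplicative, and so is the PSD rank on nonnegative kernels.

\noindent\textup{(2)} We have $\psd(\varphi^2)\le\rk\varphi$.

\noindent\textup{(3)} If $\varphi$ is a polynomial of degree at most $D$ in $t$ linear forms, then $\rk\varphi\le\binom{D+t}{t}$.
\end{observation}

\begin{lem}\label{lembounded}
Let $K>0$. If $\rk\varphi\le\rho$ and the entries of the kernel of $\varphi$ lie in $[-K,K]$, then $\rho K-\varphi$ has a nonnegative kernel of PSD rank at most $2\rho+1$.
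\end{lem}

\begin{proof}
Take a basis $f_1,\ldots,f_t$ of the span of the functions $p\mapsto\varphi(p-p')$ on $\Omega$, and choose $p_1,\ldots,p_t\in\Omega$ maximizing $|\det(f_i(p_j))|$. Cramer's rule gives $\varphi(p-p')=K\sum_{j=1}^t a_j(p)b_j(p')$ with $|a_j|\le1$ and $b_j(p')=\varphi(p_j-p')/K\in[-1,1]$. Since
$$2(1-a_jb_j)=(1-a_j)(1+b_j)+(1+a_j)(1-b_j)$$
and $t\le\rho$, the kernel of $\rho K-\varphi$ is a sum of at most $2\rho+1$ nonnegative kernels of rank at most one.
\end{proof}

We say that a polynomial $F$ is a \textit{local sum of $g$ squares} if $F=|Q|^2$ near the origin for some real analytic map $Q$ with values in $\R^g$. The following lemma combines the ideas of~\cite{Sch} and~\cite{GRT}. Its proof uses the Tarski--Seidenberg theorem, the existence of semialgebraic choice functions, and the fact that a semialgebraic function on an open set is analytic on a dense open subset; see~\cite{BCR}.

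\begin{lem}\label{lemgeneric}
Let $F$ be an integer polynomial of degree at most eight in $d$ variables, and let $\rho=\binom{d+8}{8}$. Assume that $\rho<\sqrt N$, $k\le N^{1/4}$, and $F$ is not a local sum of $k^2$ squares. Then the set $\SS$ of those $(p_1,\ldots,p_N)\in\R^{dN}$ for which the matrix $(F(p_j-p_i))$ has a PSD factorization of size $k$ has empty interior.
\end{lem}

\begin{proof}
Write $F(p-p')=\mathbf a(p')\cdot\mathbf b(p)$, where $\mathbf a$ and $\mathbf b$ are vectors of $\rho$ integer polynomials. If $\SS$ has an interior point, then it contains a tuple whose $dN$ coordinates are algebraically independent over $\mathbb Q$. Let $(A_i)$, $(B_j)$ be a corresponding factorization.

\textit{Step 1.} Let $\E$ be the linear span of the pairs $(A_i,\mathbf a(p_i))$. It lies in a space of dimension $D=k(k+1)/2+\rho<2\sqrt N$. Its reduced echelon basis has at most $D^2/4<N$ entries other than $0$ and $1$. These entries generate a field $\mathbb K$ of transcendence degree less than $N$.

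If the coordinates of each $p_i$ were algebraically dependent over $\mathbb K$, then $\mathbb K(p_1,\ldots,p_N)$ would have transcendence degree less than $N+N(d-1)=dN$ over $\mathbb Q$. So the coordinates of some $p_i$ are algebraically independent over $\mathbb K$.

\textit{Step 2.} With $U,V$ ranging over the real $k\times k$ matrices, define
\begin{align*}
\mathcal X&=\{p:\mbox{for some }U,\ \tr(AUU^\top)=\mathbf c\cdot\mathbf b(p)\mbox{ for all }(A,\mathbf c)\in\E\},\\
\mathcal Y&=\{p':\mbox{for some }V,\ (V^\top V,\mathbf a(p'))\in\E\}.
\end{align*}
Both sets contain the point $p_i$ from Step~1, and both are described by sign conditions on finitely many nonzero polynomials over $\mathbb K$. None of these polynomials vanishes at $p_i$, so $\mathcal X\cap\mathcal Y$ contains a neighborhood of $p_i$.

\textit{Step 3.} On this neighborhood, choose a semialgebraic function $U(p)$ witnessing that $p\in\mathcal X$. Take a point $p'$ near which $U$ is analytic, and let $V$ witness that $p'\in\mathcal Y$. For all $p$ near $p'$, we get
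$$F(p-p')=\tr\left(V^\top VU(p)U(p)^\top\right).$$
The right-hand side is the sum of the squares of the $k^2$ entries of $VU(p)$, which contradicts the assumption on $F$.
\end{proof}

\begin{lem}\label{lemrandom}
In the setting of Lemma~\ref{lemgeneric}, let $N$ exceed a suitable absolute constant. Choose the coordinates of $p_1,\ldots,p_N$ independently and uniformly from a set of $2^{N^4+N}$ real numbers. Then $(p_1,\ldots,p_N)\in\SS$ with probability at most $2^{-N}$.
\end{lem}

\begin{proof}
We use effective quantifier elimination~\cite[Theorem~14.16]{BPR}. An existential formula with $t$ quantified variables, $f$ free variables, and $s$ polynomials of degree at most $\delta\ge2$ is equivalent to a quantifier-free formula in which the degrees of the polynomials sum to at most $(s\delta)^{O(tf)}$.

Writing $A_i=V_i^\top V_i$ and $B_j=U_jU_j^\top$, we describe $\SS$ with $t=2Nk^2$, $f=dN$, $s=N^2$, and $\delta=8$. Here $tf\le2N^3$, so the sum of the degrees is at most $2^{N^4}$ for large $N$. Since $\SS$ has empty interior, the product of the nonzero polynomials in the resulting formula vanishes on $\SS$. The Schwartz--Zippel lemma gives the claim.
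\end{proof}

\section{A matrix completion problem with parameters}

We now express the hypothesis of Lemma~\ref{lemflat} by a system of polynomial size. Put $\Lambda=8m^2$. For $u\in\R^m$, let $\bar u=(u_1,\ldots,u_\ell)$.

\begin{defn}\label{defsys}
The parameters are $z=(u,v)\in\R^m\times\R^m$. The unknowns are the numbers $\alpha_1,\ldots,\alpha_\ell,\beta_1,\ldots,\beta_\ell$ and the entries of a symmetric matrix
$$G=\begin{pmatrix}P&R\\R^\top&P'\end{pmatrix}$$
with $m\times m$ blocks. We set $\alpha_0=\beta_0=1$ and impose the conditions
\begin{gather}
G\succeq0,\qquad R\in\H,\label{c1}\\
\alpha_{j+1}\le m|u|^2\alpha_j,\qquad\beta_{j+1}\le m|v|^2\beta_j\qquad(0\le j<\ell),\label{c2}\\
2\alpha_{j+1}\ge(u_0^2-2m|\bar u|^2)\alpha_j\qquad(0\le j<\ell),\label{c3}\\
P_{00}=\alpha_\ell,\qquad\tr P\le m\alpha_\ell,\qquad\tr P'\le m\beta_\ell,\label{c4}\\
\zeta^\top G\zeta\le\Lambda\ell^4m^2|u-v|^4,\label{c5}
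\end{gather}
where~\eqref{c5} is required for the two vectors $\zeta=(\ell u-(\ell+1)v,\,v)$ and $\zeta=(u,\,\ell v-(\ell+1)u)$.
\end{defn}

List the unknowns as $\varphi=(\varphi_1,\ldots,\varphi_c)$ and replace each equation by two opposite inequalities. The system then takes the form
$$\LL(z,\varphi)=\LL_0(z)+\varphi_1\LL_1(z)+\ldots+\varphi_c\LL_c(z)\succeq0.$$
The matrix $\LL$ is block diagonal. Its first block is $G$, and its other blocks are the slacks of the scalar inequalities. The entries of the $\LL_j$ are integer polynomials in $z$, of degree at most four for $j=0$ and at most two otherwise.

We call a number \textit{small} if it is bounded by a fixed polynomial in $\lambda$ and $L$. In particular, $m$, $c$, and the order of $\LL$ are small. We call a polynomial \textit{easy} if its kernel is nonnegative and has small PSD rank. By Observation~\ref{obsrules}, squares of polynomials of small rank are easy, and so are positive semidefinite quadratic forms in a small number of variables. Sums of a small number of easy polynomials and products of a bounded number of them are easy as well.

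\begin{lem}\label{lemyes}
If $\Gamma$ has a real zero, then there are polynomials $\varphi_j(z)$ of small rank such that $\Lambda\pm\varphi_j$, $\Lambda-\varphi_j^2$, and $y^\top\LL(z,\varphi(z))y$ are easy. Here $y$ is a vector of new variables.
\end{lem}

\begin{proof}
Take $w$ as in~\eqref{eqw} and put $\hat u=w\cdot u$ and $\hat v=w\cdot v$. These linear forms take values in $[-1,1]$ on the differences of points of $\Omega$. We set
$$G=\gamma\gamma^\top\ \mbox{ with }\ \gamma=(\hat u^\ell w,\,\hat v^\ell w),\qquad\alpha_j=\hat u^{2j},\qquad\beta_j=\hat v^{2j}.$$
Each $\varphi_j$ is a monomial of degree at most $2\ell$ in $\hat u,\hat v$ with a coefficient in $[-1,1]$. Any polynomial of degree at most $4\ell$ in $\hat u,\hat v$ has rank at most $\binom{4\ell+2}{2}\le\Lambda$. So $\Lambda\pm\varphi_j$ and $\Lambda-\varphi_j^2$ are easy by Lemma~\ref{lembounded}.

The first block of $\LL$ contributes the square of a polynomial of small rank to $y^\top\LL y$. It remains to show that the slacks of the scalar inequalities are easy.

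The equations in~\eqref{c1} and~\eqref{c4} hold identically. The slacks of the inequalities in~\eqref{c4} are $(m-|w|^2)\hat u^{2\ell}$ and $(m-|w|^2)\hat v^{2\ell}$. Those in~\eqref{c2} and~\eqref{c3} are even powers of $\hat u$ or $\hat v$ multiplied by the quadratic forms
$$m|u|^2-\hat u^2,\qquad m|v|^2-\hat v^2,\qquad 2\hat u^2-u_0^2+2m|\bar u|^2.$$
The first two forms are nonnegative by the Cauchy--Schwarz inequality. For the third, write $\hat u=u_0+\sigma$. Then $\sigma^2\le m|\bar u|^2$, so the form is at least $(u_0+2\sigma)^2$.

For the first vector $\zeta$ in~\eqref{c5}, we have
$$\zeta\cdot\gamma=\ell\hat u^{\ell+1}-(\ell+1)\hat u^\ell\hat v+\hat v^{\ell+1}=\delta^2h,$$
where $\delta=\hat u-\hat v$ and $h=\sum_{j=0}^{\ell-1}(j+1)\hat u^j\hat v^{\ell-1-j}$. The corresponding slack equals
$$\Lambda\ell^4\left(m|u-v|^2-\delta^2\right)\left(m|u-v|^2+\delta^2\right)+\delta^4\left(\Lambda\ell^4-h^2\right).$$
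The first summand is a product of positive semidefinite quadratic forms. The second is easy by Lemma~\ref{lembounded}, because $|h|\le\ell^2$. The other vector $\zeta$ is treated by exchanging $u$ and $v$.
\end{proof}

In the converse direction, we only need a completion that is the Gram matrix of analytic vectors.

\begin{lem}\label{lemno}
Let $g<2^L$, and let $\chi_0,\ldots,\chi_\ell,\chi'_0,\ldots,\chi'_\ell$ be analytic functions of $z$ near the origin with values in $\R^g$. Assume that, for every $z$ near the origin, their Gram matrix $G$ is a part of a solution of the system in Definition~\ref{defsys}. Then $\Gamma$ has a real zero.
\end{lem}

\begin{proof}
\textit{Step 1.} Induction in~\eqref{c2} gives $\alpha_\ell\le m^\ell|u|^{2\ell}$, so~\eqref{c4} implies $|\chi_i(u,v)|^2\le m^{\ell+1}|u|^{2\ell}$. Hence the Taylor series of $\chi_i$ has no terms of degree less than $\ell$. Its homogeneous part of degree $\ell$, namely
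$$b_i=\lim_{\tau\to0}\tau^{-\ell}\chi_i(\tau u,\tau v),$$
satisfies the same bound for all $u,v$. A bounded polynomial in $v$ is constant, so $b_i$ depends only on $u$. Similarly, the Taylor series of $\chi'_i$ has no terms of degree less than $\ell$, and its part $b'_i$ of degree $\ell$ depends only on $v$.

\textit{Step 2.} Passing to the limit in~\eqref{c1}, we see that the matrix with the entries $\langle b_i(u),b'_j(v)\rangle$ lies in $\H$ for all $u,v$. At $(u,v)=(\tau e_0,0)$, the conditions~\eqref{c3} and~\eqref{c4} give $|\chi_0|^2=\alpha_\ell\ge(\tau^2/2)^\ell$. Therefore $b_0(e_0)\ne0$.

\textit{Step 3.} By~\eqref{c5}, the function $\sum_i(\ell u_i-(\ell+1)v_i)\chi_i+\sum_iv_i\chi'_i$ has norm $O(|u-v|^2)$. So it vanishes on the diagonal $u=v$ together with its first derivatives. The same holds for its homogeneous part of degree $\ell+1$, which is
$$\theta(u,v)=\sum_i(\ell u_i-(\ell+1)v_i)b_i(u)+\sum_iv_ib'_i(v).$$
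The equality $\theta(u,u)=0$ shows that $\sum_iu_ib_i(u)=\sum_iu_ib'_i(u)$. We denote this common value by $(\ell+1)a(u)$. Differentiating $\theta$ with respect to $v_i$ at $v=u$, we get $b_i=\partial_ia$. The second vector $\zeta$ gives $b'_i=\partial_ia$ in the same way. By Step~2, the map $a$ satisfies the assumptions of Lemma~\ref{lemflat}.
\end{proof}

\section{Completion problems and sums of squares}

We now construct a polynomial that does not contain the unknowns $\varphi_j$. They will reappear in each of its representations as a local sum of squares.

\begin{defn}\label{defF}
Let $z$ and $y$ be as above, and let $s_1,\ldots,s_c$, $t_1,\ldots,t_c$, and $r$ be new variables. We put
$$\pi_0=\Lambda\left(|s|^2+|t|^2\right)+y^\top\LL_0(z)y,\qquad\pi_j=s_j^2-t_j^2+y^\top\LL_j(z)y\quad(1\le j\le c),$$
$$F=\pi_1^2+\ldots+\pi_c^2+2r^2\pi_0+c\Lambda r^4.$$
\end{defn}

This is an integer polynomial of degree at most eight in a small number $d$ of variables. It can be computed in time polynomial in $\lambda$ and $L$. For any $\varphi$, we have
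\begin{equation}\label{eqkey}
\pi_0+\sum_{j=1}^c\varphi_j\pi_j=y^\top\LL(z,\varphi)y+\sum_{j=1}^c\left((\Lambda+\varphi_j)s_j^2+(\Lambda-\varphi_j)t_j^2\right).
\end{equation}

\begin{lem}\label{lemFyes}
If $\Gamma$ has a real zero, then $F$ is easy.
\end{lem}

\begin{proof}
Take the polynomials $\varphi_j$ from Lemma~\ref{lemyes} and write
$$F=\sum_{j=1}^c(\pi_j-r^2\varphi_j)^2+2r^2\Big(\pi_0+\sum_{j=1}^c\varphi_j\pi_j\Big)+r^4\sum_{j=1}^c(\Lambda-\varphi_j^2).$$
The polynomials $\pi_j-r^2\varphi_j$ have small rank, so their squares are easy. The other two summands are easy by~\eqref{eqkey} and Lemma~\ref{lemyes}.
\end{proof}

\begin{observation}\label{obsquadrics}
Fix $z$. Every quadratic form $\Theta(y,s,t)$ that vanishes on the real set $Z=\{\pi_1=\ldots=\pi_c=0\}$ is a linear combination of $\pi_1,\ldots,\pi_c$.
\end{observation}

\begin{proof}
The set $Z$ is invariant under changing the sign of any $s_j$ or $t_j$. So we can group the terms of $\Theta$ by the parities of their degrees in these variables, and each group vanishes on $Z$. A group with some odd degree is either a multiple of a product of two distinct such variables, or one such variable times a linear form in $y$. For every $y$, the set $Z$ contains a point with all $s_j,t_j$ nonzero, so these groups are zero.

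Thus $\Theta=\Theta_0(y)+\sum_j(\theta_js_j^2+\theta'_jt_j^2)$. The form $\Theta-\sum_j\theta_j\pi_j$ depends only on $(y,t)$, and it vanishes whenever $t_j^2>y^\top\LL_j(z)y$ for all $j$. This is a nonempty open set, so the form is zero.
\end{proof}

\begin{lem}\label{lemFno}
If $F$ is a local sum of $g<2^L$ squares, then $\Gamma$ has a real zero.
\end{lem}

\begin{proof}
Let $F=|Q|^2$ near the origin. For each fixed $z$, the polynomial $F$ is a quartic form in $(y,s,t,r)$. Hence the Taylor expansion of $Q$ in these variables has no constant or linear terms, and its quadratic part $Q_2$ satisfies $|Q_2|^2=F$. Write
$$Q_2=\xi+r\chi+r^2\eta,$$
where $\xi$, $\chi$, $\eta$ are $\R^g$-valued forms in $(y,s,t)$ of degrees two, one, and zero. Their coefficients are analytic in $z$. Comparing the coefficients of $r^0$ and $r^2$, we get
$$|\xi|^2=\pi_1^2+\ldots+\pi_c^2,\qquad|\chi|^2+2\langle\xi,\eta\rangle=2\pi_0.$$

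Fix $z$ near the origin. By the first equality, $\xi$ vanishes on $Z$. Observation~\ref{obsquadrics} then gives real numbers $\varphi_j$ with $\langle\xi,\eta\rangle=-\sum_j\varphi_j\pi_j$. Putting $s=t=0$ in the second equality and using~\eqref{eqkey}, we obtain
$$|\chi(y,0,0)|^2=2\,y^\top\LL(z,\varphi)y.$$
So $\LL(z,\varphi)$ is the Gram matrix of the coefficients of the variables $y_i$ in $\chi/\sqrt2$. In particular, it is positive semidefinite, and $\varphi$ solves the system in Definition~\ref{defsys}. The $2m$ coefficients that correspond to the block $G$ satisfy the assumptions of Lemma~\ref{lemno}.
\end{proof}

\section{The main result}

\begin{proof}[Proof of Theorem~\ref{thrquant}]
Put $L=\lceil\log N\rceil$ and $k=\lfloor N^{1/4}\rfloor$. Construct $\Gamma$ as in Observation~\ref{obsquad} and $F$ as in Definition~\ref{defF}. The number $\rho=\binom{d+8}{8}$ is small. So, for a sufficiently large constant $C$, the assumption $N\ge(\lambda\log N)^C$ implies that $\rho<\sqrt N$ and that $N$ is large enough for Lemma~\ref{lemrandom}.

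Let $b=N^4+N$. Choose the coordinates of $p_1,\ldots,p_N\in\Omega$ independently and uniformly among the numbers $i/(m2^b)$ with $0\le i<2^b$. Compute the integer matrix
$$M(i|j)=(m2^b)^8F(p_j-p_i).$$
If it has a negative entry, replace it by the identity matrix, whose PSD rank is $N$~\cite[Example~2.11]{PSD}. All this takes time $N^{O(1)}$.

If $\Phi$ is satisfiable, then $F$ is easy by Lemma~\ref{lemFyes}. So no replacement occurs, and the PSD rank of $M$ is small. This gives~(1) once $C$ is large enough.

If $\Phi$ is not satisfiable, then $F$ is not a local sum of $k^2$ squares, by Lemma~\ref{lemFno} and the inequality $k^2<2^L$. By Lemma~\ref{lemrandom}, with probability at least $1-2^{-N}$, the matrix $(F(p_j-p_i))$ has no PSD factorization of size $k$. In this case the output has PSD rank at least $k+1>N^{1/4}$, whether or not it was replaced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrmain}]
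Apply Theorem~\ref{thrquant} with $N=\lambda^{\lceil2C/\varepsilon\rceil}$. After padding $\Phi$, we can assume that $\log N\le\lambda$, and then $(\lambda\log N)^C\le N^\varepsilon$.
\end{proof}

\begin{cor}
Let $\varepsilon>0$ and $D\ge1$ be fixed, and assume that $\exists\R\not\subseteq\mathrm{BPP}$. Then no randomized polynomial-time algorithm approximates the PSD rank of $N\times N$ matrices within a factor of $N^{1/4-\varepsilon}$. Also, no such algorithm returns a number between $\psd(M)$ and $\psd(M)^D$.
\end{cor}

\begin{proof}
Such an algorithm would solve Problem~\ref{prgap}, with the exponent $\varepsilon$ in the first case and any exponent less than $1/(4D)$ in the second.
\end{proof}

In particular, the question from~\cite{PSD} has a negative answer for the PSD rank unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The complex PSD rank lies between the real one and its half~\cite[Theorem~16]{LWW}, so the corollary holds for complex factorizations too. Under a stronger assumption, we get an exponential gap, in contrast with the algorithm for bounded PSD rank in~\cite{Sh18}.

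\begin{cor}
Assume that 3-SAT on $\nu$ variables has no randomized algorithm with running time $2^{O(\sqrt\nu)}$. Then, for some constant $C'$, no randomized polynomial-time algorithm distinguishes $N\times N$ matrices of PSD rank at most $(\log N)^{C'}$ from those of PSD rank greater than $N^{1/4}$.
\end{cor}

\begin{proof}
Write the 3-SAT instance as an instance of ETR of length $\nu^{O(1)}$, and apply Theorem~\ref{thrquant} with $N=2^{\lceil\sqrt\nu\rceil}$.
\end{proof}

Two questions remain open. First, unlike the reduction in~\cite{Sh17}, ours is randomized, and we do not know how to choose the points $p_i$ deterministically. Second, we have neither proved nor disproved that the PSD rank is hard to approximate within $N^{1-\varepsilon}$, which would match the trivial upper bound $N$. A matrix of PSD rank $k$ has rank at most $k^2$, so a proof would have to produce matrices of rank $N^{O(\varepsilon)}$ and PSD rank at least $N^{1-\varepsilon}$. The parameter count in Lemma~\ref{lemgeneric} does not reach beyond the exponent $1/4$.

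\end{document}
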